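\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{An alternative between easiness and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The intertwiners of an easy quantum group are spanned by partitions by definition. We show that in a large class of quantum groups and subfactors such a description is forced by the failure of property (T). Consider an irreducible subfactor of sufficiently large index $\delta^2$ whose nontrivial bimodules at depth two all have dimension at least $4\delta$. Then its standard invariant has property (T), or it is Temperley--Lieb, or it comes from one of the groups $U_n$, $O_n$, $SO_n$, $Sp_n$. The factor $4$ cannot be replaced by $2$. As an application, we determine for large $n$ the projective versions of all quantum subgroups of $U_n^+$ containing the irreducible $SU(2)$. This is a quantum analogue of a theorem of Dynkin.
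\end{abstract}

\maketitle

\section*{Introduction}

This article is about the intertwiners between the alternating tensor powers $u\ot\bar u\ot u\ot\cdots$ of an irreducible representation $u$ of a compact quantum group. They form a \emph{planar algebra} in the sense of Jones \cite{J99}, as does the standard invariant of any irreducible subfactor of finite index. The simplest planar algebras are spanned by pair partitions. They belong to the orthogonal group $O_n$, its half-liberation $O_n^*$ and the free orthogonal quantum group $O_n^+$.

Banica and Speicher \cite{BS09} call a quantum group \emph{easy} if partitions span its intertwiner spaces. The orthogonal easy quantum groups have been classified, see \cite{BCS10} and \cite{RW16}. A decisive step is due to Raum and Weber \cite{RW14}, who identified the group-theoretical categories of partitions with certain normal subgroups of $\Z_2^{*\infty}$ and found uncountably many of them. The problem behind this program is to understand quantum groups \emph{without} assuming easiness. It has mostly been studied for quantum groups containing a large classical group such as $O_n$ or $S_n$, whose intertwiners are at least linear combinations of partitions. We refer to \cite{BBCC13} and \cite{M26}.

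Here we assume no classical symmetry at all. For the hyperoctahedral quantum groups of \cite{RW14}, the representation $u\ot\bar u$ has a summand of dimension $\dim u-1$. We ask what can happen if there is no small summand. Our main theorem, Theorem \ref{ThmMain}, answers this up to property (T). \emph{Let $V$ be the generating object of an irreducible subfactor planar algebra, of sufficiently large dimension $\delta$, and suppose that all nontrivial summands of $V\bar V$ and $\bar VV$ have dimension at least $4\delta$. Then the planar algebra fails to have property (T) if and only if it is Temperley--Lieb or the planar algebra of $U_n$, $O_n$, $SO_n$ or $Sp_n$.} Nothing is assumed about the number of summands, about generators, about higher tensor powers, or about a braiding or a fibre functor. So $O_n^+$, $O_n^*$ and $O_n$, together with $SO_n$ and $Sp_n$, are singled out by a condition which does not mention partitions.

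Dynkin \cite{D52} showed that for $n\geq 8$ the only connected group strictly between the irreducible $SU(2)$ and $SU_n$ is $SO_n$ or $Sp_n$, according to the parity of $n$. In Theorem \ref{ThmDynkin} we prove a quantum version for large $n$: \emph{at the level of projective versions, the only additional quantum group is the free one.} Thus a three-dimensional group of symmetries already excludes all exotic quantum groups. For large odd $n$, exactly six quantum groups lie between $SO_3$ and $O_n^+$.

Let us describe the closest earlier work. Bisch, Jones and Liu \cite{BJ00}, \cite{BJL17} classified planar algebras generated by one two-box under a bound on the dimension of the three-box space. Our hypothesis gives no such bound. For compact groups, our theorem is related to Larsen's alternative \cite{K04}. Property (T) was proved for $q$-deformations by Arano \cite{A18} and C.~Jones \cite{CJ16}, and Vaes and Valvekens \cite{VV19} extended \.Zuk's criterion \cite{Z03} to tensor categories. Like these last authors we use local positivity, but our main task is to determine the cases of equality. The currents of Section \ref{SectCurrents} are a planar form of the harmonic cocycles of Shalom \cite{S00}. The use of the first box outside Temperley--Lieb follows Jones \cite{J12}. The observation that a box which is unitary in two directions transports a conserved quantity is known from dual-unitary circuits \cite{BKP20}.

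We do not compute the lower bounds on $\delta$ and $n$, and we obtain the analogue of Dynkin's theorem only for $SU(2)$.

Section \ref{SectPlanar} fixes the notation. In Section \ref{SectCurrents} we attach a current to every planar algebra without property (T). Sections \ref{SectTwo} and \ref{SectHigher} construct a half-liberating crossing out of the current, and Section \ref{SectClass} derives the classification. The last two sections contain the consequences for quantum groups.

\section{Planar algebras}\label{SectPlanar}

By a \emph{planar algebra} $\cP$ we always mean an irreducible subfactor planar algebra \cite{J99}. We think of its box spaces as
\[\cP_{k,+}=\End(V\bar VV\cdots),\qquad \cP_{k,-}=\End(\bar VV\bar V\cdots)\qquad(k\text{ factors}),\]
where $V$ is an irreducible object of dimension $\delta$. Statements about $\cP_k$ refer to both shadings. The summands of the powers of $V\bar V$ form the \emph{even category} of $\cP$. A quantum subgroup $G\subseteq U_n^+$ with irreducible fundamental representation has a planar algebra $\cP(G)$ with $\delta=n$.

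Throughout, $\delta$ is large and $\Delta=\delta^2-1$. The constants in $O(\cdot)$ are absolute, and $o(1)$ tends to zero as $\delta\to\infty$, uniformly in all other data.

The trace $\Tr$ is normalized by $\Tr(1)=\delta^k$ on $\cP_k$, and $\|T\|_2^2=\Tr(T^*T)$. We number the $2k$ legs of a $k$-box clockwise from the upper left. If $I$ is a set of cyclically consecutive legs, then $T_I$ is the morphism obtained by bending the legs in $I$ up and all others down. It has the same $2$-norm as $T$. For $T\in\cP_2$ we write $\hat T$ for the rotation by one click. The Jones projection $e\in\cP_2$ is minimal and central, and
\[\hat 1=\delta e,\qquad \hat e=\delta^{-1}1,\qquad \hat Te=\delta^{-1}\Tr(T)e.\]
We let $d_\pm$ be the least trace of a nonzero projection under $1-e$ in $\cP_{2,\pm}$.

The noncrossing pair partitions span the \emph{Temperley--Lieb} subalgebra $TL$. Its Jones--Wenzl projection $J_m$ has trace $[m+1]$, where $[1]=1$, $[2]=\delta$ and $[m+1]=\delta[m]-[m-1]$. In particular $[3]=\Delta$ and $[4]=\delta(\Delta-1)$. A box is \emph{uncappable} if joining any two adjacent legs gives zero.

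Property (T) for $\cP$ means property (T) for its even category, as defined by Popa and Vaes. We use it in the following form, see \cite[Section 5]{PV15} and \cite[Sections 4 and 6]{GJ16}. On the Hilbert modules over the affine annular category of $\cP$, each labelled annular tangle acts with a norm bounded independently of the module. Let $L$ be the tangle consisting of one essential circle, which maps weight $(0,+)$ to weight $(0,-)$. Then $\cP$ fails to have property (T) if and only if there are Hilbert modules in which $L^*L$ has eigenvalues $\lambda^2<\delta^2$ arbitrarily close to $\delta^2$.

\section{Associating currents to planar algebras}\label{SectCurrents}

A \emph{marked $k$-box} is a linear combination of $\cP$-labelled diagrams in a disc with $2k$ legs, each having one marked point on a string. We write $X$ for a single marked string. For $T\in\cP_k$, let $T^{(p)}$ be $(-1)^{p-1}$ times the box $T$ with a mark on its $p$-th leg.

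\begin{definition}
A \emph{current} on $\cP$ assigns a number to each closed labelled diagram on the sphere with two unordered marks. It is invariant under isotopy and linear with respect to the evaluation of unmarked discs in $\cP$. For marked $k$-boxes $v,w$, let $\langle v,w\rangle$ be the value of $v$ glued to the mirror image of $w$. We require the following.
\begin{itemize}
\item[(C1)] The form $\langle\cdot,\cdot\rangle$ is positive semidefinite, and $\|X\|^2=\delta$.
\item[(C2)] For every $T\in\cP_k$, the sum $\sum_{p=1}^{2k}T^{(p)}$ is a null vector.
\item[(C3)] A circle with one mark is a null vector, for both shadings.
\end{itemize}
\end{definition}

By the Cauchy--Schwarz inequality, a null vector remains null inside any larger diagram. We identify null vectors with zero and denote by $\cH_k$ the resulting Hilbert space of marked $k$-boxes.

\begin{example}\label{ExLie}
Let $G\subseteq U_n^+$ contain a connected semisimple compact group acting irreducibly. Choose a basis $(iA_a)$ of its Lie algebra with $\sum_a\Tr(A_a^2)=n$. Putting $A_a$ at both marks and summing over $a$ defines a current on $\cP(G)$. An identity between marked boxes then means that it holds for each $A_a$.
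\end{example}

\begin{proposition}\label{PropCurrent}
A planar algebra without property (T) carries a current.
\end{proposition}
\begin{proof}
Take a unit vector $\xi_+$ with $L^*L\xi_+=\lambda^2\xi_+$ and $0<\lambda<\delta$, and put $\xi_-=\lambda^{-1}L\xi_+$. Interpret a mark as a difference of two diagrams: the one with $\xi_+$ in the adjacent unshaded region, minus the one with $\xi_-$ in the adjacent shaded region. This turns marked boxes into vectors of the module. Since $\xi_\pm$ have weight zero, their inner products only depend on the glued diagram on the sphere. The sum in (C2) telescopes to zero. We have $\|X\|^2=2(\delta-\lambda)$, while a marked circle has norm $\delta-\lambda$.

Rescale the inner product so that $\|X\|^2=\delta$. A marked circle now has squared norm $\delta(\delta-\lambda)/2$. The value of any closed diagram is of the form $\langle AX,X\rangle$ for an annular tangle $A$, so it stays bounded as $\lambda\to\delta$. A limit along an ultrafilter satisfies (C1)--(C3). Finally, we average over the two orders of the marks. This preserves positivity, because exchanging the marks in $\langle v,v\rangle$ gives the squared norm of the mirror image of $v$.
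\end{proof}

From now on we fix a current. The space $\cH_k$ is a bimodule over $\cP_k$. For $1\leq p\leq k$ put $X_p=1^{(p)}$, and let $N=X_1+\dots+X_k$. Then $T^{(p)}=X_pT$ and $T^{(2k+1-p)}=-TX_p$, so (C2) says that $N$ commutes with all morphisms. Hence, for a nonzero projection $P$, the number
\[\ell(P)=\|NP\|^2/\Tr(P)\]
only depends on the isomorphism class of the object $P$.

Define $\omega_m\in\cP_m$ by $\Tr(\omega_mT)=\langle X_1T,X_m\rangle$. It is self-adjoint since the marks are unordered. We have $\omega_1=1$, and for $m\geq2$ both partial traces of $\omega_m$ vanish by (C3). If $I=\{p,\dots,p+m-1\}$, an isotopy gives
\begin{equation}\label{EqTwoPoint}
\langle S^{(p)},T^{(p+m-1)}\rangle=\Tr(\omega_mS_IT_I^*).
\end{equation}

Bending all legs of a marked box upwards makes $\cH_i$ a $*$-representation of $\cP_{2i}$. In particular, $\psi(T)=\delta^{-1}\langle TX,X\rangle$ is a state on $\cP_2$ with $\psi(e)=0$. We put $f=-\omega_2$. Then
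\begin{equation}\label{Eqf}
\Tr(fT)=\delta\psi(\hat T),\qquad fe=e,\qquad \Tr(f)=0.
\end{equation}

\begin{lemma}\label{LemCut}
Let $v\in\cH_i$, and let $Z\in\cP_{2i}$ be a projection with $Zv=v$ whose nonzero subprojections all have trace at least $D$. Then $\|Tv\|\leq D^{-1/2}\|T\|_2\|v\|$ for every morphism $T$ defined on these $2i$ legs. In particular,
\[\|f(1-e)\|\leq\delta/\sqrt{d_+d_-}.\]
\end{lemma}
\begin{proof}
The first claim holds because $D\|ZT^*TZ\|\leq\Tr(T^*T)$. Applying it to $v=X$ and $Z=1-e$ in \eqref{Eqf} gives $\|f\|_2^2\leq\delta^2/d_\mp$ for $f\in\cP_{2,\pm}$. On the other hand, $d_\pm\|f(1-e)\|^2\leq\|f\|_2^2$.
\end{proof}

\begin{definition}
The current is \emph{thin} if $f(1-e)\leq 3/10$ for both shadings. A \emph{half-crossing} is a pair of self-adjoint unitaries $\tau\in\cP_{3,\pm}$ with $\tau X_1\tau=X_3$.
\end{definition}

By Lemma \ref{LemCut}, every current is thin if $d_\pm\geq4\delta$. In Example \ref{ExLie}, Schur's lemma shows that a half-crossing is, up to sign, the half-liberating partition, which exchanges the two outer tensor factors.

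\section{Thin currents and two-boxes}\label{SectTwo}

The following identity is the source of all restrictions on $\cP_2$.

\begin{lemma}\label{LemKey}
For every projection $P\in\cP_2$ we have
\begin{equation}\label{EqKey}
\tfrac12\|P(X_1-X_2)P\|^2=\Tr\big(f(\hat P\hat P^*+\hat P^*\hat P)\big)+\Tr(fP)-\Tr(P).
\end{equation}
\end{lemma}
\begin{proof}
Since $PNP=NP$, the parallelogram law shows that the left-hand side is $\|PX_1P\|^2+\|PX_2P\|^2-\frac12\|NP\|^2$. The first two terms are $-\langle P^{(4)},P^{(1)}\rangle$ and $-\langle P^{(2)},P^{(3)}\rangle$, and $\|NP\|^2=2\Tr(P)-2\Tr(fP)$. Now use \eqref{EqTwoPoint}.
\end{proof}

\begin{lemma}\label{LemThree}
If the current is thin, then $\dim\cP_2\leq3$. In case of equality, both minimal projections under $1-e$ have trace $(\frac12+o(1))\delta^2$.
\end{lemma}
\begin{proof}
Suppose that $f(1-e)\leq\eta$ for both shadings. Let $P\leq1-e$ be a nonzero projection of trace $p\delta^2$. Since $\Tr(e\hat P\hat P^*)=p\Tr(P)$, equation \eqref{EqKey} gives
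\begin{equation}\label{EqHold}
0\leq\frac{\|P(X_1-X_2)P\|^2}{2\Tr(P)}\leq 2p(1-\eta)+3\eta-1.
\end{equation}
With $\eta=3/10$ we get $p\geq1/14$. By Lemma \ref{LemCut} we may therefore take $\eta=14/\delta$, and then $p\geq\frac12-O(\delta^{-1})$. Thus $(1-e)\cP_2$ is $\C$, $\C^2$ or $M_2(\C)$.

In the last case put $Y=X_1-X_2$. Every minimal $P\leq1-e$ has $p\leq\frac12$, so $\|PYP\|^2=O(\delta)$ by \eqref{EqHold}. A Hilbert bimodule over $M_2(\C)$ is a multiple of $M_2(\C)$, so polarization yields $\|(1-e)Y(1-e)\|^2=O(\delta)$. This is impossible, as $\|Y\|^2=2\delta^2$ and $\|eY\|,\|Ye\|\leq2$.
\end{proof}

To pass from estimates to exact equalities we will use the following remark twice.

\begin{lemma}\label{LemRoots}
Let $a,c,h,g$ be real numbers. Suppose that $c(1-\theta^2)+h\theta+g\theta^2\geq0$ for both roots $\theta$ of $\theta^2=a\theta+1$. Then $g\geq0$ and $|ca-h|\leq g\max|\theta|$. If $g=0$, both expressions vanish.
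\end{lemma}
\begin{proof}
The expression equals $\theta^2(g-(ca-h)/\theta)$, and the roots have opposite signs.
\end{proof}

\begin{proposition}\label{PropTwo}
Suppose that the current is thin and that $\dim\cP_2=3$. For each shading there is a minimal projection $P\leq1-e$ such that $\sigma=1-2P$ satisfies $\sigma X_1\sigma=X_2$. In particular, there is a half-crossing.
\end{proposition}
\begin{proof}
Primes will denote the shading $-$. Choose self-adjoint elements $S,S'$ orthogonal to $1$ and $e$, normalized such that
\[S^2=aS+(1-e),\qquad S'^2=a'S'+(1-e).\]
Their eigenvalues are bounded by Lemma \ref{LemThree}, and hence so are $\beta=\psi(S)$ and $\beta'=\psi'(S')$. Rotation by two clicks maps $S$ to $\pm S$.

Assume first that the sign is $+$. We may then take $S'=\hat S$, and \eqref{Eqf} gives
\[f=e+\frac{\delta\beta'S-(1-e)}{\Delta},\qquad f'=e+\frac{\delta\beta S'-(1-e)}{\Delta}.\]
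Let $\theta$ be a root of $\theta^2=a\theta+1$, and let $P$ be the corresponding spectral projection of $S$. Put $T=(1+\theta^2)P=1-e+\theta S$. Then $\hat T=\delta e-\delta^{-1}+\theta S'$, and
\begin{align*}
\Tr(f'\hat T^2)&=\delta^2-2-2\beta\theta+(\delta\beta a'-1)\theta^2,\\
\Tr(fT^2)&=-1-\theta^2+\delta\beta'(2\theta+a\theta^2),\\
\Tr(T^2)&=\Delta(1+\theta^2).
\end{align*}
So $(1+\theta^2)^2$ times \eqref{EqKey} equals $c(1-\theta^2)+h\theta+g\theta^2$, where
\[c=\delta^2-4,\qquad h=2\delta\beta'-4\beta,\qquad g=\delta(2\beta a'+\beta'a)-6.\]
If the sign is $-$, then $\hat S$ and $\hat S'$ are skew-adjoint, so \eqref{Eqf} forces $\beta=\beta'=0$. The same computation then gives $g=-6$, contradicting Lemma \ref{LemRoots}. Hence the sign is $+$.

Put $\eps=ca-h$, and define $g',\eps'$ by exchanging the shadings. By Lemma \ref{LemRoots} we have $g,g'\geq0$, $\eps=O(g)$ and $\eps'=O(g')$. The variances
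\[r=\psi(S^2)-\psi(S)^2=1+a\beta-\beta^2,\qquad r'=1+a'\beta'-\beta'^2\]
are nonnegative as well. Substituting $a=(h+\eps)/c$ and its counterpart for $a'$, we find
\[g+g'+6(r+r')=\frac{3\delta(\beta\eps'+\beta'\eps)+6(\beta\eps+\beta'\eps')}{\delta^2-4}=O(\delta^{-1})(g+g').\]
Therefore $g=g'=r=r'=0$.

Since $r=0$, the state $\psi$ vanishes on one of the two minimal projections under $1-e$. Call it $Q$ and call the other one $P$. Then $QX_ie=eX_iQ=0$ for $i=1,2$. Since $g=0$, the elements $X_1$ and $X_2$ have the same compressions to $P$ and to $Q$. Their compressions to $e$ vanish by (C3). Their off-diagonal blocks are opposite, because $N$ commutes with $\cP_2$. Comparing blocks, we get $\sigma X_1\sigma=X_2$. The same holds for the other shading, and $\tau=(\sigma\ot1)(1\ot\sigma)(\sigma\ot1)$ is a half-crossing.
\end{proof}

\section{Planar algebras with trivial two-boxes}\label{SectHigher}

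In this section we assume that $\dim\cP_2=2$ and $\cP\neq TL$. Then $f=(\delta^2e-1)/\Delta$. Let $k\geq3$ be minimal with $\cP_k\neq TL_k$. The orthogonal complement of $TL_k$ consists of the uncappable boxes, which are the elements of $J_k\cP_kJ_k$ of trace zero.

For $m\leq k$ and a nonzero projection $P\leq J_m$ of trace $d$, we put
\[y(P)=\langle X_1P,NP\rangle/d,\qquad\mu(P)=\|PX_1P\|^2/d.\]
We abbreviate $y_m=y(J_m)$, $\ell_m=\ell(J_m)$ and $\kappa=\delta^2/(\Delta(\Delta-1))$.

\begin{lemma}\label{LemY}
We have
\[\ell(P)=\ell_{m-1}-1+2y(P),\qquad\mu(P)=\frac1\Delta\Big(\frac{\delta d}{[m]}-1\Big),\qquad y(P)^2\leq\mu(P)\ell(P).\]
In particular $d\geq[m]/\delta$. The numbers $y_m$ do not depend on the shading and are at least $1$. Moreover, $y_2=1+\Delta^{-1}$, $y_3=1+\kappa$, $\ell_2=2y_2$ and $\ell_3=3+o(1)$.
\end{lemma}
\begin{proof}
Both partial traces of $P$ equal $\frac d{[m]}J_{m-1}$. Hence $\|(N-X_1)P\|^2=d\,\ell_{m-1}$, which is the first formula. The second follows from \eqref{EqTwoPoint}, applied to the two ends of the first string. The inequality is the Cauchy--Schwarz inequality for $PX_1P$ and $NP$. From $J_m\ot1\cong J_{m+1}\oplus J_{m-1}$ and (C3) we get
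\[\delta[m+1](\ell_m+1)=[m+2]\ell_{m+1}+[m]\ell_{m-1}.\]
This amounts to $y_{m+1}=1+\frac{[m]}{[m+2]}y_m$, and $y_1=1$.
\end{proof}

\begin{lemma}
We have $k=3$.
\end{lemma}
\begin{proof}
Suppose that $k\geq4$. Let $D$ be the least trace of a nonzero projection under $J_4$, taken over both shadings. Then $D\leq[5]\leq\delta^4$.

Consider $v=J_2X_1J_2$, which has $\|v\|^2=\Delta-1$ by Lemma \ref{LemY}. We regard it as a vector on four legs, the marked string giving the two middle ones. It lies in the range of $J_2\ot J_2=J_4+Z_2+Z_0$, where $Z_i\cong J_i$. These three objects have no common summand, as $\cP_3=TL_3$. By (C3) we have $Z_0v=0$. The left partial trace of $v=X_1-eX_1-X_1e$ is $-2\delta^{-1}X$. So the middle Jones projection $e_2$ satisfies $\|e_2v\|=2/\delta$. Since $Z_2e_2Z_2=(1-2\delta^{-2})Z_2$, we get $\|Z_2v\|=O(\delta^{-1})$.

Let $m\geq4$ and $T\in J_m\cP_mJ_m$. View $T$ as a morphism $\tilde T$ from the ends of its first two strings to its other legs. Then $\Tr(\omega_mT)=\pm\langle\tilde Tv,w\rangle$ with $w=J_{m-2}X_{m-2}J_{m-2}$, and $\|w\|^2\leq[m-1]$. Applying Lemma \ref{LemCut} to $J_4v$ and to $Z_2v$ gives
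\begin{equation}\label{EqFar}
|\Tr(\omega_mT)|=O\big(\delta D^{-1/2}[m-1]^{1/2}\|T\|_2\big).
\end{equation}

Now take an uncappable $x\in\cP_k$ with $\|x\|_2=1$. For $|I|=m<k$ we have $x_Ix_I^*=J_m/[m+1]$. By (C2) and \eqref{EqTwoPoint},
\[\langle x^{(1)},x^{(k)}+x^{(k+1)}+x^{(k+2)}\rangle=1-2y_{k-1}\leq-1.\]
The three terms on the left have the form $\Tr(\omega_mT)$ with $T=x_Ix_I^*$ and $m=k,k+1,k$. For $m=k+1$ we have $\|T\|_2^2=\|x_I^*x_I\|_2^2=1/[k]$. For $m=k$, the element $T$ is positive of trace $1$, so $\|T\|_2^2\leq\delta/[k]$ by Lemma \ref{LemY}. In both cases $[m-1]\|T\|_2^2\leq2$. Hence \eqref{EqFar} gives $D=O(\delta^2)$. In particular $J_4$ is not minimal, and $k=4$.

Choose a projection $P\leq J_4$ of trace $D$. For $m=4$, the vector $w$ is of the same kind as $v$, and $\tilde P$ commutes with $J_4$ and $Z_2$. Lemma \ref{LemCut} therefore gives the sharper bound
\begin{equation}\label{EqFour}
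D\big(y_3-y(P)\big)=-\Tr(\omega_4P)\leq\Delta-1+O(\delta^{-2}).
\end{equation}
Write $D=\Delta-1+\gamma$, so that $\mu(P)=\gamma/(\Delta(\Delta-1))$ and $\gamma\geq0$. Lemma \ref{LemY} shows that $y(P)=O(\delta^{-1})$ and $\ell(P)=2+o(1)$. Then \eqref{EqFour} gives $D=(1+o(1))\delta^2$. Consequently $D\kappa=1+o(1)$ and $D|y(P)|\leq(1+o(1))\sqrt{2\gamma}$, and \eqref{EqFour} becomes
\[\gamma+1-(1+o(1))\sqrt{2\gamma}\leq o(1).\]
The left-hand side is at least $\frac12-o(1)$, a contradiction.
\end{proof}

Write $J=J_3$, which is central in $\cP_3$. Let $\Omega$ be the compression of $\omega_2\ot1+\omega_3$ to $1\ot J_2$. For every projection $P\leq1\ot J_2$ we have
\[2\Tr(\Omega P)=\Tr(P)\big(\ell(P)-1-\ell_2\big).\]
So $\Omega$ is central in this corner. It equals $-y_2$ on the summand of trace $\delta$ complementary to $J$, and it equals $y(P)-1$ on a minimal projection $P\leq J$. For $T$ in the corner, $\Tr(\Omega T)$ is the pairing of $T$ with $X$ and $NJ_2$. Hence Lemma \ref{LemCut} gives $\|\Omega\|_2^2\leq\delta\ell_2$, that is,
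\begin{equation}\label{EqBessel}
\|\Omega J\|_2^2\leq\delta(2y_2-y_2^2)=\delta(1-\Delta^{-2}).
\end{equation}
Note also that $\omega_3J=\Omega J-\Delta^{-1}J$ and $\Tr(\Omega J)=[4]\kappa=\delta y_2$.

For self-adjoint $S,T\in\cP_3$ put
\[b(S,T)=\re\langle X_1S,TX_2\rangle=-\re\Tr(\omega_3S_IT_I^*),\qquad I=\{5,6,1\}.\]
Here $T\mapsto T_I$ is a rotation by two clicks. For a projection $P\leq J$ of trace $d$ we have $\|PX_3P\|=\|PX_1P\|$. Using $X_3=N-X_1-X_2$, we obtain an analogue of \eqref{EqKey}:
\begin{equation}\label{EqKeyThree}
\tfrac12\|P(X_1-X_3)P\|^2=2d\mu(P)-dy(P)+b(P,P).
\end{equation}

\begin{lemma}\label{LemMultOne}
We have $J\cP_3\cong\C^2$, and both minimal projections under $J$ have trace $(\frac12+o(1))\delta^3$.
\end{lemma}
\begin{proof}
Let $P\leq J$ be minimal of trace $d$, and put $y=y(P)$. By \eqref{EqBessel} we have $d(1-y)^2\leq\delta$.

Suppose that $y<\frac12$. Then $d\leq4\delta$, and Lemma \ref{LemY} gives $y=O(\delta^{-1})$ and $\ell(P)=1+o(1)$. Hence $d=(1+o(1))\delta$. Write $\delta d=\Delta+\gamma$, so that $\mu(P)=\gamma/\Delta^2$ and $\delta^2|y|\leq(1+o(1))\sqrt\gamma$. Since $\Tr(\Omega(J-P))=(2+o(1))\delta$, the Cauchy--Schwarz inequality gives $\|\Omega(J-P)\|_2^2\geq(4-o(1))/\delta$. So \eqref{EqBessel} yields $(\Delta+\gamma)(1-2y)+4\leq\delta^2+o(1)$, and thus
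\[\gamma+3-(2+o(1))\sqrt\gamma\leq o(1).\]
This is impossible.

Hence $y\geq\frac12$. Lemma \ref{LemY} now gives $\mu(P)\geq1/9$ and $d\geq\delta^3/10$. By \eqref{EqBessel}, the operators $\Omega J$ and $\omega_3J$ have norm $O(\delta^{-1})$. Write $P$ as a multiple of $J$ plus an uncappable box. The terms of $b(P,P)$ which involve the uncappable part are then $O(\delta^2)$. So is $b(J,J)$, because $b(1,1)=0$ and $\|1-J\|_2^2=2\delta$. Therefore \eqref{EqKeyThree} equals
\[d\big(2d\delta^{-3}-1+O(\delta^{-1})\big),\]
and $d\geq(\frac12-o(1))\delta^3$. It follows that $J\cP_3$ is $\C^2$ or $M_2(\C)$. Polarization excludes the second case as in Lemma \ref{LemThree}, since $\|J(X_1-X_3)J\|^2=(2+o(1))\delta^3$.
\end{proof}

\begin{proposition}\label{PropThree}
The elements $\tau=\delta^{-1}(\Delta\omega_3+1)$ form a half-crossing.
\end{proposition}
\begin{proof}
Let $x$ be self-adjoint and uncappable with $x^2=ax+J$. Its eigenvalues are bounded by Lemma \ref{LemMultOne}. Write $\Omega J=\kappa J+\beta x$ and $x_I=\zeta x$, where $\zeta^3=1$. Put $c=\kappa(\Delta-3)=1+o(1)$. Then \eqref{EqBessel} reads
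\begin{equation}\label{EqBeta}
\beta^2\leq\frac{\delta^2}{\Delta^2}-\kappa^2=\frac c{\Delta-1}.
\end{equation}

In terms of the Temperley--Lieb diagrams $E_i=\delta e_i$ we have
\[J=1-\tfrac\delta\Delta(E_1+E_2)+\tfrac1\Delta(E_1E_2+E_2E_1).\]
Rotation by two clicks permutes $1,E_1E_2,E_2E_1$ cyclically. A union of $i$ circles has value $\delta^i$ if both marks lie on the same circle, and value $0$ otherwise. Expanding, we find
\[\frac{b(J,J)}{[4]}=\frac2\Delta-\frac2{\Delta^2(\Delta-1)},\qquad\frac{b(x,J)}{[4]}=-\frac{\beta\re\zeta}\Delta,\qquad\frac{b(x,x)}{[4]}=\frac1\Delta-\kappa-\beta a.\]
Let $\theta^2=a\theta+1$ and $P=(J+\theta x)/(1+\theta^2)$. After multiplication by $(1+\theta^2)^2/[4]$, the first two terms on the right of \eqref{EqKeyThree} become
\[\frac2\Delta\Big(\Delta-\frac1\Delta-1-\theta^2\Big)-(1+\kappa)(1+\theta^2)-\beta(2\theta+a\theta^2).\]
Adding the third term, we obtain $c(1-\theta^2)+h\theta+g\theta^2$ with
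\[h=-2\rho\beta,\qquad g=-4\kappa-2\beta a,\qquad\rho=1+\frac{\re\zeta}\Delta\leq\kappa(\Delta-1).\]
By Lemma \ref{LemRoots}, we have $g\geq0$ and $\eps:=ca-h=O(g)$. Eliminating $a$ gives
\[g=4\Big(\frac{\rho\beta^2}c-\kappa\Big)-\frac{2\beta\eps}c.\]
By \eqref{EqBeta}, the first term is nonpositive and the second is $O(\delta^{-1})g$. We conclude that $g=0$, that $\zeta=1$, and that equality holds in \eqref{EqBeta}. Thus
\[(\Omega J)^2=(\kappa^2+\beta^2)J+\beta(2\kappa+\beta a)x=\frac{\delta^2}{\Delta^2}J,\]
which means $\tau^2J=J$.

The trace of $\tau$ against each of $1,E_1E_2,E_2E_1$ is $\delta^2$, and against $E_1$ and $E_2$ it is $\delta$. This shows that $\tau$ exchanges the two morphisms $\cup\ot1$ and $1\ot\cup$, whose ranges span $1-J$. So $\tau$ is a self-adjoint unitary. It also shows that the Temperley--Lieb part of $\tau$ is invariant under rotation by two clicks. As $\zeta=1$, we get $\tau_I=\tau$. By \eqref{EqTwoPoint}, the vector $\tau^{(1)}$ is therefore orthogonal to $\tau^{(p)}$ for $p=2,3,5,6$. Now (C2) gives $\langle\tau^{(1)},\tau^{(4)}\rangle=-\|\tau\|_2^2$. Hence $\tau^{(1)}=-\tau^{(4)}$, that is, $X_1\tau=\tau X_3$.
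\end{proof}

\section{The classification}\label{SectClass}

We now show that a half-crossing makes the even category symmetric. The tool is a cancellation property.

\begin{lemma}\label{LemCancel}
Suppose that the current is thin. A morphism $T$ with $X_1T=TX_1$ is of the form $1\ot T'$. The analogous statement holds for the last string.
\end{lemma}
\begin{proof}
Let $I$ consist of the two ends of the first string. By \eqref{EqTwoPoint} we have $\|X_1T-TX_1\|^2=2\Tr((1-f)T_IT_I^*)$. Since $1-f\geq\frac7{10}(1-e)$, this vanishes only if $T_I=eT_I$.
\end{proof}

\begin{proposition}\label{PropThin}
Let $\cP\neq TL$ carry a thin current, with $\delta$ sufficiently large. Then there is a half-crossing, $\delta$ is an integer $n$, and $\cP$ is isomorphic to the planar algebra of $U_n$, $O_n$, $SO_n$ or $Sp_n\subseteq U_n$.
\end{proposition}
\begin{proof}
A half-crossing $\tau$ exists by Lemma \ref{LemThree} and Propositions \ref{PropTwo} and \ref{PropThree}. It commutes with $X_2=N-X_1-X_3$. Let $B=V\bar V$, with unit $\iota$ and multiplication $m$. Conjugation by the unitary $\Sigma=(\tau\ot1)(1\ot\tau)\in\End(B\ot B)$ exchanges $X_1$ with $X_3$ and $X_2$ with $X_4$. By Lemma \ref{LemCancel}, we can multiply $\Sigma$ by a phase so that $\Sigma(\iota\ot1)=1\ot\iota$, and then $\Sigma^2=\lambda$ is a scalar.

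Let $\Sigma_i\colon B^{\ot i}\ot B\to B\ot B^{\ot i}$ be the evident product of $i$ copies of $\Sigma$. For $T\colon B^{\ot i}\to B^{\ot j}$, the morphism $\Sigma_j(T\ot1)\Sigma_i^*$ commutes with $X_1$ and $X_2$, so it equals $1\ot T'$. We have $\Sigma_i(1\ot\iota)=\lambda^i\iota\ot1$, and hence $T'=\lambda^{j-i}T$. Taking $T=\iota$ shows that $\lambda=1$. So $\Sigma$ is natural and involutive, and it defines a unitary symmetry on the even category.

By the Doplicher--Roberts theorem \cite{DR89}, the even category is the representation category of a compact group $K$. The symmetry is the flip, twisted by the signs of a central element $z$ with $z^2=1$. Then $B$ is a C$^*$-algebra of dimension $\delta^2$ with a faithful ergodic action of $K$, and this action determines $\cP$. The group $K$ is infinite, because $\ell$ takes the value $i$ on the unit of $\cP_i$ and is thus unbounded on irreducible objects. Hence $B\cong M_n(\C)\ot\C^r$ with $n\geq2$. By Lemma \ref{LemThree}, all nontrivial subrepresentations of $B$ have dimension greater than $\delta^2/4$. Applied to the centre of $B$ this gives $r=1$, so $K\subseteq PU_n$. Applied to the line spanned by a unitary implementing $z$, it gives $z=1$.

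The complexified Lie algebra of $K$ is a nonzero subrepresentation of $M_n(\C)$. If $\dim\cP_2=2$, it follows that $K=PU_n$. Otherwise, let $\sigma=1-2P$ be as in Proposition \ref{PropTwo}. The morphism $\sigma m\Sigma(\sigma\ot\sigma)$ commutes with the marks on the first and on the last string. So it is a multiple of $m$ by Lemma \ref{LemCancel}, and it equals $m$ since $\sigma\iota=\iota$. Thus $\sigma$ is a unitary involutive anti-automorphism of $M_n(\C)$. By the Skolem--Noether theorem, its centralizer in $PU_n$ is conjugate to $PO_n$ or $PSp_n$, and the complexified Lie algebra of the centralizer is the range of $P$. This centralizer contains $K$, and $K$ acts irreducibly on the range of $P$. Hence $K$ is $PO_n$, $PSO_n$ or $PSp_n$.
\end{proof}

\begin{theorem}\label{ThmMain}
There is an absolute constant $\delta_0$ with the following property. Let $\cP$ be an irreducible subfactor planar algebra with $\delta\geq\delta_0$, such that all nontrivial irreducible summands of $V\bar V$ and $\bar VV$ have dimension at least $4\delta$. Then exactly one of the following holds.
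\begin{enumerate}
\item $\cP$ has property (T).
\item $\cP$ is the Temperley--Lieb planar algebra.
\item $\delta$ is an integer $n$, and $\cP$ is the planar algebra of $U_n$, $O_n$, $SO_n$ or $Sp_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
If (1) fails, there is a current by Proposition \ref{PropCurrent}. It is thin by Lemma \ref{LemCut}, so Proposition \ref{PropThin} applies. Conversely, the even categories in (2) and (3) are infinite and have the Haagerup property \cite{PV15}, those in (3) being amenable. So they do not have property (T).
\end{proof}

\begin{example}
The following examples illustrate the hypothesis and the first alternative.
\begin{itemize}
\item[(a)] The hyperoctahedral quantum groups of \cite{RW14} have $d_\pm\leq\delta-1$. The irreducible representation of $S_n^+$ of dimension $n-1$ has $d_\pm=\delta$.
\item[(b)] The representation $\Lambda^2\C^r$ of $U_r$ has $\delta=r(r-1)/2$ and, for large $r$, it has $d_\pm=r^2-1>2\delta$. It satisfies none of (1)--(3). So the factor $4$ cannot be replaced by $2$.
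\item[(c)] The fundamental representation of $SU_q(r)$ with $0<q<1$ and $r\geq3$ has $d_\pm=\Delta$, and it does not fall under (2) or (3). For $\delta\geq\delta_0$ we recover its property (T), compare \cite{A18}, without any knowledge of the unitary dual of the Drinfeld double.
\end{itemize}
\end{example}

\section{Consequences for easy quantum groups}

Let $G\subseteq U_n^+$ have irreducible fundamental representation $u$. Its \emph{projective version} $PG$ is generated by the coefficients of $u\ot\bar u$. By Tannaka--Krein duality, the concrete planar algebra $\cP(G)$ determines $PG$ as a subgroup of $PU_n^+$. Recall that $PO_n^+=PU_n^+$ and $PO_n^*=PU_n$, and that $PG$ is classical if $\cP(G)$ contains the half-liberating partition. Since $PG$ is of Kac type, $\cP(G)$ has property (T) if and only if the discrete dual of $PG$ does, see \cite{A18} and \cite{PV15}.

\begin{corollary}\label{CorEasy}
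Let $n\geq\delta_0$, and suppose that all nontrivial irreducible subrepresentations of $u\ot\bar u$ and $\bar u\ot u$ have dimension at least $4n$.
\begin{itemize}
\item[(a)] Either the dual of $PG$ has property (T), or $PG$ is monoidally equivalent to the projective version of $O_n^+$, $O_n^*$, $O_n$, $SO_n$ or $Sp_n$.
\item[(b)] If $G$ contains a connected compact group acting irreducibly, then $PG$ is conjugate to one of these five projective versions.
\end{itemize}
\end{corollary}
\begin{proof}
Part (a) is Theorem \ref{ThmMain}. For (b), use the current of Example \ref{ExLie} for the commutator subgroup. If $\cP(G)\neq TL$, the half-crossing is the half-liberating partition up to sign. So $PG$ is a closed subgroup of $PU_n$, and it can serve as the group $K$ in the proof of Proposition \ref{PropThin}.
\end{proof}

For instance, the hypothesis holds automatically if $O_n\subseteq G$, which is the situation of \cite{BBCC13}.

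\section{Quantum groups containing the irreducible $SU(2)$}

Let $G\subseteq U_n^+$ contain the image of the $n$-dimensional irreducible representation of $SU(2)$. Here small summands cannot be excluded in advance, and we will check thinness directly.

Under $SU(2)$ we have $M_n(\C)=\bigoplus_{s=0}^{n-1}W_s$ with $\dim W_s=2s+1$. So for each shading, the minimal projections of $\cP_2(G)$ partition $\{0,\dots,n-1\}$ into \emph{classes}. For a class $A$, let $P_A$ be its projection, $d_A$ its trace, and $\nu_A(s)=(2s+1)/d_A$ for $s\in A$. We use the current of Example \ref{ExLie} given by the three spin matrices. Then $f$ takes on $P_A$ the value
\[f_A=\sum_{s\in A}\nu_A(s)x_s,\qquad x_s=1-\frac{2s(s+1)}{n^2-1}.\]
Let $M$ be the class of $1$ for the opposite shading. Since $P_MX=X$, Lemma \ref{LemCut} and \eqref{Eqf} give
\begin{equation}\label{EqSum}
\sum_Ad_Af_A^2\leq n^2/d_M.
\end{equation}

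The rotation of the projection onto $W_s$ acts on $W_t$ by a scalar $\frac{2s+1}nR(s,t)$. Up to sign, $R(s,t)$ is $n$ times a $6j$-symbol. We have $R(s,0)=1$, $R(s,1)=R(1,s)=x_s$ and $|R|\leq1$. We use the three-term recursion for $6j$-symbols \cite{SG75} in two ways.
\begin{itemize}
\item[(R1)] With $\alpha_t=t(n^2-t^2)$ and $R_t=R(s,t)$, we have
\[\alpha_{t+1}(R_{t+1}-R_t)-\alpha_t(R_t-R_{t-1})=-2s(s+1)(2t+1)R_t.\]
\item[(R2)] If $s+s'<n$, the highest summand of the span of products $W_sW_{s'}$ is $W_{s+s'}$. If $t<2s<n$, then $W_sW_s$ contains $W_t$ or $W_{t+1}$.
\end{itemize}
For (R2), note that the highest weight vector of $W_s$ is the $s$-th power of the raising operator. The $W_t$-component of $W_sW_s$ is given by a $6j$-symbol, and two consecutive zeros would propagate up to $t=2s$.

The function $\phi_A(t)=\sum_{s\in A}\nu_A(s)R(s,t)$ represents $\frac n{d_A}\hat P_A$. It is therefore constant on the classes of the opposite shading, and
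\begin{equation}\label{EqPlancherel}
\sum_t(2t+1)\phi_A(t)^2=n^2/d_A.
\end{equation}

\begin{lemma}\label{LemClasses}
There are absolute constants $\eps>0$ and $r_0$ such that the following holds for large $n$. If $\{1\}$ is not a class for either shading, then every class other than $\{0\}$ has $d_A\geq\eps n$, and there are at most $r_0$ classes.
\end{lemma}
\begin{proof}
Suppose that a class $A\neq\{0\}$ has largest element $s\leq\eps n$, where $\eps\leq1/20$. Choose $i$ with $n/20\leq is\leq n/10$. The products of $2i$ matrices from the range of $P_A$ span a $G$-invariant subspace. By (R2), it only involves $W_t$ with $t\leq n/5$, so $f\geq9/10$ on it. It contains $W_{is}W_{is}$, so its dimension is at least a fixed positive multiple of $n^2$. By \eqref{EqSum}, $d_M$ is bounded by a constant $C$ independent of $\eps$. Hence $M$ contains some $t$ with $2\leq t\leq C$.

Summing (R1) gives
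\[\alpha_{j+1}(R_{j+1}-R_j)=-2s'(s'+1)\sum_{l\leq j}(2l+1)R_l,\qquad R_l=R(s',l).\]
So if $\eps$ is small enough, $R(s',\cdot)$ is positive and strictly decreasing on $[0,C]$ for all $s'\in A$. Then $\phi_A(t)<\phi_A(1)$, a contradiction. This proves the first claim.

Now \eqref{EqSum} gives $\sum_Af_A^2\leq1+\eps^{-2}$ for both shadings. Let $r$ be the number of classes. Divide \eqref{EqKey} for $P_A$ by $d_A$ and sum over $A$. The elements $d_A^{-1/2}\hat P_A$ form an orthonormal basis of the commutative algebra of two-boxes of the opposite shading. Denoting its classes by $A'$, we obtain
\[r\leq2\sum_{A'}f_{A'}+\sum_Af_A\leq3\sqrt{r(1+\eps^{-2})}.\qedhere\]
\end{proof}

\begin{lemma}\label{LemThin}
If $n$ is large and $\{1\}$ is not a class for either shading, then the current is thin.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such quantum groups with $n\to\infty$ and with classes $A\neq\{0\}$ satisfying $f_A>3/10$. By \eqref{EqSum} and Lemma \ref{LemClasses} we have $d_A=O(n)$. Passing to a subsequence, the distribution of $x_s$ under $\nu_A$ converges to a probability measure $\nu$ on $[-1,1]$. For each $\eta>0$, the class $A$ has boundedly many elements above $\eta n$, and their weights are bounded below. In particular $\nu$ is purely atomic.

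For fixed $t$, (R1) shows that $R(s,t)-p_t(x_s)\to0$ uniformly in $s$, where $p_t$ is the Legendre polynomial. Since $\phi_A$ takes at most $r_0$ values, so does $t\mapsto\int p_t\,d\nu$. Hence the sequence $\int_{(-1,1)}p_t\,d\nu$ takes finitely many values. It tends to zero, so it vanishes eventually. The restriction of $\nu$ to $(-1,1)$ thus has a polynomial density, and being atomic it is zero. It follows that, uniformly, each $s\in A$ is either $o(n)$ or $n-o(n)$.

We claim that, uniformly for $t\leq n^{3/4}+2$, we have $R(s,t+1)-R(s,t)\to0$ in the first case and $R(s,t+1)+R(s,t)\to0$ in the second. For bounded $t$ this follows from $p_t(\pm1)=(\pm1)^t$. If $t\to\infty$, then by (R1) every pointwise limit $(\varrho_i)_{i\in\Z}$ of the sequences $R(s,t+i)$ is a bounded solution of $\varrho_{i+1}+\varrho_{i-1}=\pm2\varrho_i$. Such a solution is constant or alternating, according to the sign. This proves the claim.

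Consequently, the increments of $h(t)=\phi_A(t)+\phi_A(t+1)$ tend to zero uniformly for $t\leq n^{3/4}$. As $h$ takes at most $r_0^2$ values, we get $h(t)=h(0)+o(1)$ on this range. But $h(0)=1+f_A>1$. So the left-hand side of \eqref{EqPlancherel} is at least a fixed positive multiple of $n^{3/2}$, while the right-hand side is $O(n)$.
\end{proof}

\begin{theorem}\label{ThmDynkin}
Let $n$ be sufficiently large, and let $G\subseteq U_n^+$ be a compact quantum group containing the irreducible $SU(2)$. Then $PG$ is one of
\[SO_3,\qquad PO_n\ (n\text{ odd})\ \text{ or }\ PSp_n\ (n\text{ even}),\qquad PU_n,\qquad PU_n^+.\]
\end{theorem}
\begin{proof}
Suppose that $\{1\}$ is a class for some shading. The rotation of its projection separates all $W_t$, since the $x_t$ are distinct. So $\cP_2(G)=\cP_2(SU(2))$ for both shadings. After identifying $\bar V$ with $V$, these algebras contain the flip. Hence $\cP_3(G)$ contains the half-liberating partition, and $PG\subseteq PU_n$. This group preserves $W_1$, so it normalizes $SO_3$. By Schur's lemma it equals $SO_3$.

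Otherwise the current is thin by Lemma \ref{LemThin}. As in the proof of Corollary \ref{CorEasy}(b), Proposition \ref{PropThin} shows that $PG$ is $PU_n^+$, $PU_n$, or a conjugate of $PO_n$, $PSO_n$ or $PSp_n$. The bilinear form in question is invariant under $SU(2)$. It is therefore unique up to a scalar, symmetric for odd $n$ and alternating for even $n$. Finally, $PSO_n=PO_n$ for odd $n$.
\end{proof}

\begin{corollary}
For large odd $n$, the compact quantum groups between the irreducible $SO_3$ and $O_n^+$ are exactly
\[SO_3,\qquad SO_3\times\Z_2,\qquad SO_n,\qquad O_n,\qquad O_n^*,\qquad O_n^+.\]
\end{corollary}
\begin{proof}
By Theorem \ref{ThmDynkin}, the fixed vectors of such a quantum group $G$ in even tensor powers are those of $SO_3\times\Z_2$, $O_n$, $O_n^*$ or $O_n^+$. If there are no nonzero fixed vectors in odd tensor powers, then $G$ is one of these four. Otherwise, $u$ is an irreducible representation of $PG$ of dimension $n$. Neither $PU_n$ nor $PU_n^+$ has such a representation. So $G$ is a subgroup of index two in $SO_3\times\Z_2$ or in $O_n$.
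\end{proof}

\end{document}
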